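\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{theoremnon}{Main Theorem}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\title{Points of Low Degree on the Modular Curves $X_1(p)$}
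\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every $\eps>0$ and every large prime $p$, the modular curve $X_1(p)$ has at most $p^C$ points of degree at most $p^{1-\eps}$, where $C$ is an absolute constant. Up to the $\eps$, this is the whole range of degrees in which $X_1(p)$ is expected to have only cusps. The result is unconditional and effective. It needs no bound for the Mordell--Weil rank of $J_1(p)$, and no assumption on the fields of definition or on isogenies between conjugate points.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime. Extending work of Mazur \cite{Mazur} and Kamienny \cite{Kamienny}, Merel \cite{Merel} proved that the points of degree $d$ on $X_1(p)$ are cusps once $p$ is large in terms of $d$. Oesterl\'e's form of the bound is $(1+3^{d/2})^2$ (see \cite{DKSS}), and Yap \cite{Yap} has recently found a new proof of Merel's theorem.

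On $X_0(N)$, Ozman and Siksek \cite{OS} found all the quadratic points for the fifteen non-hyperelliptic curves of genus $3$, $4$, $5$ whose Jacobians have rank $0$. The general questions behind their paper have since moved a long way. The generalized Ogg conjecture is proved in \cite{NNWZZ}. \c{T}urca\c{s} \cite{Turcas} deduces the boundedness of isogenies in every fixed degree from the Bombieri--Lang conjecture. He also reports that Alp\"oge has announced a proof of that conjecture, together with a bound of the shape $p\ll d^4$ in Serre's uniformity question.

Our concern is what happens when the degree grows with the level. If $p\equiv 1 \pmod 3$ then $X_1(p)$ has a CM point of degree $(p-1)/3$. Hindry and Silverman \cite{HS} asked whether CM curves have the largest possible order of magnitude of torsion. If so, there are no non-cuspidal points of degree $o(p)$. Derickx and Stoll \cite{DS} obtain this from conjectures on the scarcity of newforms of large analytic rank. Unconditionally, theorems of Faltings, Frey \cite{Frey} and Abramovich \cite{Abramovich} show that the points of degree $\le cp^2$ are finite in number, for some $c>0$. However, the general bounds for this number depend on the rank of $J_1(p)$, and they are either more than exponential in $p$ \cite{Remond} or not explicit \cite{GGK}.

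In this paper we obtain a polynomial bound almost up to the degree at which the CM points appear. The degree of a point $P\in X_1(p)(\Qbar)$ is $[\Q(P):\Q]$.

\begin{theoremnon}
There is an absolute constant $C$ with the following property. For every $\eps>0$ and every prime $p>p_0(\eps)$, the curve $X_1(p)$ has at most $p^C$ points of degree at most $p^{1-\eps}$. The $j$-invariants of the non-cuspidal ones have Weil height at most $p^C$. Both $C$ and $p_0(\eps)$ are effectively computable.
\end{theoremnon}

Summing over $p$ gives a statement about torsion.

\begin{cor}
Let $\eps>0$ and $A\ge 1$, and let $d$ be large in terms of $\eps$. Apart from at most $d^{(C+1)A}$ values of the $j$-invariant, no elliptic curve over a number field of degree $\le d$ has a rational point of prime order $p$ with $d^{1+\eps}<p\le d^A$.
\end{cor}

CM curves do not occur here (Proposition~\ref{prop:large}). So if the announced bound $p\ll d^4$ is granted, we may take $A=5$ and drop the condition $p\le d^A$. We make no use of that announcement.

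We stress that Main Theorem falls short of the expected statement, which is that all these points are cusps. We count the exceptions but do not eliminate them.

\subsection*{The Classical Approach}
Write $X=X_1(p)$ and $J=J_1(p)$. Let $P$ have degree $d$ and let $\bP$ be the sum of its conjugates. This is a rational divisor, and so gives an element of $J(\Q)$. When $J(\Q)$ is finite, one can recover $\bP$ by sieving and by Riemann--Roch, as is done in \cite{OS} for $X_0(N)$. For large $p$ only a quotient of $J$ has rank $0$. The method of formal immersions uses that quotient, but it needs all the conjugates of $P$ to reduce to cusps modulo some prime. This can be guaranteed only for $d\ll\log p$.

\subsection*{Our Approach}
We use the quotient of rank $0$ through the N\'eron--Tate pairing. By Kato's theorem, a smoothed form $t$ of the operator $\sum_{n\le p}T_n/n$ almost annihilates $J(\Q)\otimes\R$. Thus $\langle \bP,t\bP\rangle$ is small. We expand it as a sum of $d^2$ terms $\langle P_i,tP_j\rangle$. The $d$ diagonal terms are normally positive, of the order of the height $h$ of $j(P)$. We obtain a contradiction if each of the others is at least $-p^{-1+\eps/2}h$.

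If the curves attached to $P_i$ and $P_j$ are not linked by an isogeny of small degree, we get this inequality from an auxiliary modular form in two variables, which vanishes along the Hecke correspondences making up $t$. The inequality can fail only at polynomially many points, or along a curve of small degree in $X\times X$. We show that every such curve is a Hecke correspondence. The isogenous conjugates may be numerous, and we treat them in packets, using the Hodge index theorem.

The closest earlier work known to us is that of Parent \cite{Parent}. He combines the winding quotient with Mumford's inequality \cite{Mumford} to bound, under a conjecture of Brumer, the heights of the quadratic points of $X_0(p)$ that do not come from $X_0^+(p)(\Q)$. Auxiliary divisors on the square of a curve go back to Vojta \cite{Vojta}. Counting exceptional points by averaging the Hodge index inequality over them is familiar from work on the Bogomolov conjecture \cite{LSW,YYZ}.

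\subsection*{Notation}
We may suppose that $\eps<1/2$, and we put $\eta=\eps/20$. The prime $p$ is large in terms of $\eps$, and all implied constants are absolute and effective. We use the model of $X$ over $\Q$ that classifies pairs $(E,\pm R)$ with $R$ of order $p$. Its genus is $g\sim p^2/24$, and its $j$-map has degree $V=(p^2-1)/2$. For a non-cuspidal point $y$ on a modular curve, $h(y)$ is the absolute logarithmic Weil height of $j(y)$. We call a set of $j$-invariants \emph{negligible} if it has at most $p^{O(1)}$ elements, each of height at most $p^{O(1)}$.

\section{Heights on Modular Curves}\label{sec:heights}

For squarefree $m\le p^4$ prime to $p$, let $Y_m/\Qbar$ be the modular curve of $\Gamma(p)\cap\Gamma_0(m)$. In this section $Y$ is $X$ or one of the $Y_m$, and $V_Y\le p^8$ is the degree of its $j$-map. There are no elliptic points, and the genus satisfies $g_Y\asymp V_Y$.

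\subsection{The admissible pairing}
We use Zhang's adelic line bundles and admissible metrics \cite{Zhang93,Zhang95}. Heights, intersection numbers and sums over places are normalized so as not to depend on the field of definition. By the Hodge index theorem \cite{YZ}, the formula $\|M\|^2=-M^2$ defines a seminorm on integrable adelic $\R$-line bundles of degree $0$.

Let $\mu_v$ be the canonical measure at a place $v$. Let $g_v(y,z)$ be the Green function, which is $+\infty$ on the diagonal and has mean $0$ for $\mu_v$. For finite $v$,
\begin{equation}\label{eqn:finite}
g_v(y,z)=i_v(y,z)+\gamma_v(y,z).
\end{equation}
Here $i_v\ge0$ is the intersection number on the semistable model, and $\gamma_v$ is the Green function of the reduction graph. The function $|\gamma_v|$ is bounded by the diameter of that graph.

Let $\xi$ be the admissible canonical bundle divided by $2g_Y-2$. It is nef of degree $1$, and we write $h_\xi$ for its height function. Let $\bar y$ be the admissible divisor of a point $y$. We regard $y$ as the vector $y-\xi$ in $\mathrm{Jac}(Y)(\Qbar)\otimes\R$, with the N\'eron--Tate pairing $\langle y,z\rangle=-(\bar y-\xi)\cdot(\bar z-\xi)$. By adjunction,
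\begin{equation}\label{eqn:NT}
|y|^2=2g_Yh_\xi(y)-\xi^2,\qquad
\langle y,z\rangle=h_\xi(y)+h_\xi(z)-\xi^2-\sum_v g_v(y,z)\quad(y\ne z).
\end{equation}
The divisor of $\Delta(\tau)(d\tau)^6$ is supported on the cusps. So by the Manin--Drinfeld theorem every cusp $c$ is the zero vector, and $h_\xi(c)=\xi^2/2g_Y$.

Finally let $\lambda=V_Y^{-1}j^*\mathcal{O}(1)$, with the Weil metrics. It is nef of degree $1$, and $\lambda^2=0$. By equidistribution \cite{Yuan}, for every integrable $M$,
\begin{equation}\label{eqn:equi}
M\cdot\lambda=\lim h_M(y_n)
\end{equation}
whenever the $y_n$ are distinct points whose $j$-invariants are roots of unity.

\subsection{Coordinate discs}
Fix an archimedean place. Write $\mu$ for $\mu_v$ and $dA$ for hyperbolic area. Every $y\in Y(\C)$ is the centre of an embedded coordinate disc $|s|<2$ such that, on $|s|\le 1$,
\begin{equation}\label{eqn:disc}
V_Y\,\mu\ll |ds|^2\ll dA .
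\end{equation}
Indeed, near a cusp of width $w$, in the region $\im\tau\ge 2w$, we take a disc of small fixed radius in the coordinate $e^{2\pi i\tau/w}$. Elsewhere the injectivity radius is bounded below, and we take a hyperbolic disc of small fixed radius. The second inequality in \eqref{eqn:disc} is then clear. At any point, $g_Y\mu$ is the largest value of $|\omega|^2$ for a holomorphic differential $\omega$ of norm $1$. The first inequality therefore follows from the mean value inequality.

The next lemma is a weak form of known estimates; compare \cite{MU,Mayer}.

\begin{lemma}\label{lem:xi}
We have $\xi^2\le 2\,\xi\cdot\lambda\ll(\log p)/V_Y$.
\end{lemma}

\begin{proof}
The first inequality says that $(\xi-\lambda)^2\le0$. Using the section of $j^*\mathcal O(1)$ that vanishes at the cusps,
\[
V_Y\,\xi\cdot\lambda=\frac{V_Y\,\xi^2}{2g_Y}+\sum_v\int\log^+|j|_v\,d\mu_v .
\]
At a finite place the locus $|j|_v>1$ is a union of open discs, and so carries no mass. At an infinite place $\log^+|j|\ll\im\tau$ in the standard fundamental domain. By \eqref{eqn:disc}, a cusp of width $w$ contributes $\ll w\log(2w)/V_Y$. The widths add up to $V_Y$, so
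\begin{equation}\label{eqn:logj}
\sum_v\int\log^+|j|_v\,d\mu_v\ll\log p .
\end{equation}
The lemma follows.
\end{proof}

\subsection{Mumford's inequality}
We need Mumford's inequality on $X$ with a very small error term. For earlier bounds on Green functions of modular curves see \cite{Bruin}.

\begin{lemma}\label{lem:mumford}
On $X$ we have $g_v\ge i_v-\kappa_v$ for finite $v$ and $g_v\ge-\kappa_v$ for infinite $v$, where $\kappa_v\ge0$ and $\kappa:=\sum_v\kappa_v\ll(\log p)/p$. Hence
\begin{equation}\label{eqn:mumford}
\langle y,z\rangle\le h_\xi(y)+h_\xi(z)+\kappa\qquad(y\neq z),
\end{equation}
and any $b\le p$ distinct points $y_1,\dots,y_b$ satisfy
\begin{equation}\label{eqn:sum}
|y_1+\dots+y_b|^2\ll g\sum_i h_\xi(y_i)+b\log p .
\end{equation}
\end{lemma}

\begin{proof}
The curve $X$ has good reduction away from $p$. Over $\Z_p[\zeta_p]$ it has a semistable model whose special fibre consists of two Igusa curves, crossing at the supersingular points with bounded thickness \cite[V.2]{DR}. So the reduction graph has diameter $\ll(\log p)/p$, and \eqref{eqn:finite} deals with the finite places.

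Let $v$ be infinite and fix $z$. Let $\nu$ be normalized Lebesgue measure on the unit coordinate disc at $z$, and put $G(y)=\int g_v(y,\cdot)\,d\nu$. By \eqref{eqn:disc} and the mean value inequality, $g_v(y,z)\ge G(y)-O(1/V)$. We shall show that $G\ge -O((\log p)/V)$.

Let $a_0$ be a median of $G$ for $dA$, and put $u=G-a_0$. Then $\int\nabla u\cdot\nabla\psi=2\pi\int\psi\,d(\nu-\mu)$ for Lipschitz $\psi$. By Selberg's bound $\lambda_1\ge3/16$ \cite{Selberg}, if $\psi$ vanishes on at least half of the area then
\begin{equation}\label{eqn:poincare}
\int\psi^2\,dA\ll\int|\nabla\psi|^2 .
\end{equation}
For $a\ge0$ take $\psi=(-u-a)_+$, and put $I(a)=\int\psi\,dA$. Then $\int|\nabla\psi|^2\le2\pi\int\psi\,d\mu\ll I(a)/V$. The set where $\psi>0$ has area $-I'(a)$. So \eqref{eqn:poincare} and Cauchy--Schwarz give $I(a)\ll -I'(a)/V$. Thus $I(0)\ll1$, and $I(a_1)\le1/V$ for some $a_1\ll(\log p)/V$. The mean value inequality on the disc at any point $y$ now gives
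\[
-u(y)\le a_1+O(I(a_1)+1/V)\ll(\log p)/V .
\]
Next take $\psi=\min(u_+,a)$, whose energy is at most $2\pi a$. This shows that $\{u>a\}$ has area $\ll1/a$. Taking $\psi=u_+$ and using $\nu\ll dA$ gives $\int u_+^2\,dA\ll1$. So the area of $\{u>a\}$ is $\ll\min(V,a^{-1},a^{-2})$, and $\int u_+\,dA\ll\log p$. As $\int G\,d\mu=0$, we get $-a_0=\int u\,d\mu\ll(\log p)/V$. This proves the bound for $G$.

Finally, \eqref{eqn:mumford} follows from \eqref{eqn:NT}, and \eqref{eqn:sum} follows on expanding the square.
\end{proof}

\subsection{Heights of most points}
Let $Y$ be mapped to an abelian variety. Let $M$ and $N$ be the pull-backs to $Y$ of two symmetric $\R$-line bundles, with their canonical metrics. We say that $N$ \emph{dominates} $M$ if $N+M$ and $N-M$ come from nef classes on the abelian variety. In that case $N\pm M$ are nef adelic line bundles.

\begin{lemma}\label{lem:most}
Suppose that $N$ dominates $M$, that $\deg N\le AV_Y$, and that $N\cdot\lambda\le A\log p$. Then for all non-cuspidal $y$ with $j(y)$ outside a negligible set,
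\[
\Bigl|h_M(y)-\frac{\deg M}{V_Y}h(y)\Bigr|\ll A\Bigl(\sqrt{(h(y)+\log p)\log p}+\frac{h(y)}{p}\Bigr).
\]
\end{lemma}

\begin{proof}
Put $M_0=M-(\deg M)\lambda$. A nef $L$ satisfies $\|L-(\deg L)\lambda\|^2\le2(\deg L)\,L\cdot\lambda$. Applying this to $N\pm M$ gives $\|M_0\|^2\ll A^2V_Y\log p$. Also $|M_0\cdot\lambda|\le A\log p$.

Let $\tilde y$ be the divisor $y$ with the following Green functions. At a finite place we take $i_v(y,\cdot)$. At an infinite place we take $\log^+(1/|V_Ys|)$, where $s$ is the coordinate on the disc at $y$. These functions are non-negative and have positive curvature. Hence
\begin{equation}\label{eqn:tilde1}
\tilde y\cdot\tilde y'\ge0\quad(y\ne y'),\qquad \xi\cdot\tilde y\ge h_\xi(y).
\end{equation}

At a finite place, $i_v(y,\cdot)$ vanishes outside an open disc. The curvature of $M$ has no mass there, because a map from an open disc to an abelian variety has constant reduction. Nor has that of $\lambda$, because the points above the Gauss point of the $j$-line have residue curves of positive genus. (They cover the reduction of $X$, or an Igusa curve.) At an infinite place we have $|c_1(M)|\le c_1(N)\le(\deg N)g_Y\mu$. Also $\log^+|j|$ is uniformly Lipschitz on the coordinate discs that meet $|j|=1$. It follows that
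\begin{equation}\label{eqn:tilde2}
M\cdot\tilde y=h_M(y)+O(A),\qquad V_Y\,\lambda\cdot\tilde y=h(y)+O(1).
\end{equation}
Put $u_y=\tilde y-\lambda$. The quantity to be estimated is thus $M_0\cdot u_y+O(A\log p)$.

We claim that $\|u_y\|^2\ll h(y)+p^{O(1)}$. The number $\|\tilde y-\bar y\|^2$ is a sum of local energies. At an infinite place the energy is $\ll\log p$, by \eqref{eqn:disc} and Selberg's bound. At a finite place it is $\gamma_v(y,y)$. The total length of the reduction graphs is at most $5\cdot10^8g_Y^2V_Y^5$, by Javanpeykar's bound for Belyi curves \cite[Theorem 1.1.1]{Javanpeykar}. Together with Lemma~\ref{lem:xi}, this gives $\|u_y\|^2\ll|y|^2+p^{O(1)}$. On the other hand,
\[
|y|^2\le2g_Y\,\xi\cdot\tilde y=2g_Y\bigl(\xi\cdot\lambda+\lambda\cdot\tilde y+(\xi-\lambda)\cdot u_y\bigr)
\ll h(y)+\log p+\sqrt{V_Y\log p}\,\|u_y\| .
\]
The claim follows.

If $h(y)$ exceeds a suitable fixed power of $p$, then $\|M_0\|\,\|u_y\|\le Ah(y)/p$ and we are done. The other points fall into $O(\log p)$ ranges $H\le h(y)+\log p<2H$. For $n$ distinct points in one range, \eqref{eqn:tilde1}, \eqref{eqn:tilde2} and the claim give
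\[
\Bigl\|\frac1n\sum u_y\Bigr\|^2\ll\frac{p^{O(1)}}{n}+\frac{H}{V_Y}.
\]
So once $n$ exceeds a fixed power of $p$, the mean of $M_0\cdot u_y$ over these points is $O(A\sqrt{H\log p})$. We apply this separately to the points where $M_0\cdot u_y$ is large and positive, and to those where it is large and negative. There are at most $p^{O(1)}$ of each.
\end{proof}

On $X$, take $M=N$ to be the bundle whose height is $|y|^2$. It has degree $2g$. By \eqref{eqn:NT}, \eqref{eqn:equi} and Lemma~\ref{lem:xi} we may take $A\ll1$. Thus, outside a negligible set,
\begin{equation}\label{eqn:compare}
|y|^2\ge p\quad\Longrightarrow\quad h(y)\asymp|y|^2 .
\end{equation}

\section{Points of Low Degree have Large Height}

The first half of the next proof is the argument of Hindry and Silverman \cite{HS}, written with Elkies' smoothing \cite[VI.5]{Lang}.

\begin{prop}\label{prop:large}
Let $P=(E,\pm R)$ be a non-cuspidal point of degree $d\le p^{1-\eps}$ on $X$. Then $j(E)$ is not integral, so $E$ does not have complex multiplication. Moreover $|P|^2\gg p^{1+\eps}$.
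\end{prop}

\begin{proof}
We take $E$ and $R$ to be defined over $K=\Q(P)$. Suppose first that at each finite place where $j(E)$ is not integral, $R$ lies in the subgroup $\mu_p$ of the Tate curve. Then the N\'eron local heights $\ell_v(aR)$, for $a\not\equiv0\pmod p$, are non-negative at all finite places \cite[VI.4]{Silverman}. So their sum over the $d$ complex embeddings is at most $0$.

At a complex embedding write $E(\C)=\C/(\Z+\Z\tau)$ with $\tau$ reduced. The local height has the Fourier expansion $\sum c_\omega\psi_\omega$, where $\omega$ runs over the non-zero lattice points, the $\psi_\omega$ are characters, and $c_\omega=\im\tau/2\pi|\omega|^2$. Put
\[
\ell^*=\sum c_\omega e^{-1/pc_\omega}\psi_\omega .
\]
Positivity of the heat kernel gives $\ell^*\le\ell+1/p$. Also $\ell^*(0)\ll\im\tau+\log p$.

Choose the embedding at which $\im\tau$ takes its largest value $y_0$, and use it to define $\rho(a)=1+\operatorname{Re}\psi_1(aR)$. This function on $\Z/p\Z$ takes values in $[0,2]$ and has non-negative Fourier transform. So $\sum_a\rho(a)\ell^*(aR)$ is non-negative at every embedding, and is $\gg py_0$ at the chosen one. Summing over the embeddings gives $py_0\ll d(y_0+\log p)$. This is false for $d\le p^{1-\eps}$.

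Hence at some finite place $v$ the curve $E$ is a twist of the Tate curve with parameter $q$, and $R$ is a $p$-th root of $q^a$ with $p\nmid a$. It follows that $p\mid\ord_v(q)$. Moreover $P$ lies in the residue disc of a cusp $c$ of width $p$, on which $q^{1/p}$ is a coordinate. In our model these cusps are defined over $\Q$. So the normalized contribution of $v$ to $\sum_v i_v(P,c)$ is at least $(\log2)/d$. Now $\langle P,c\rangle=0$ and $h_\xi(c)\le\xi^2$. By \eqref{eqn:NT} and Lemma~\ref{lem:mumford},
\[
h_\xi(P)\ge\sum_vg_v(P,c)\ge\frac{\log2}{d}-\kappa\ge\frac1{2d}.
\]
Thus $|P|^2\ge g/d-\xi^2\gg p^{1+\eps}$.
\end{proof}

\section{The Mordell--Weil Input}

For $p\nmid n$, let $T_n$ be the correspondence that sends $(E,R)$ to the sum of the $(E/C,R)$, over all subgroups $C$ of order $n$. Let $\langle a\rangle$ send $(E,R)$ to $(E,aR)$. Put
\[
B=p^{1+\eta},\qquad k=\lfloor p^{3-2\eta}\rfloor,\qquad
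k_n=\big\lceil ke^{-2\pi n/B}/n\big\rceil,\qquad
t=\frac1k\sum_{\substack{n\le p^{1+2\eta}\\ p\nmid n}}k_nT_n .
\]
Note that $k_n/k\le2/n$. All cusp forms of weight $2$ on $\Gamma_1(p)$ are new. The operator $t$ is therefore normal for the N\'eron--Tate pairing, and its eigenvalues are its eigenvalues $t_f$ on the newforms $f$.

\begin{lemma}\label{lem:kato}
Every eigenvalue satisfies $|t_f|\le p^{1/2+\eta}$. On $J(\Q)\otimes\R$, the operator $t$ has norm at most $p^{-1/3}$.
\end{lemma}

\begin{proof}
The first statement follows from the bound $|a_n(f)|\le\sigma_0(n)\sqrt n$. For the second, split the integral $L(f,1)=2\pi\int_0^\infty f(iy)\,dy$ at $y=1/B$, and apply the Fricke involution to the lower part. As $B/p=p^\eta$, we obtain
\[
L(f,1)=\sum_{n\ge1}\frac{a_n(f)}{n}e^{-2\pi n/B}+O(p^{-1}).
\]
Truncating the sum and rounding its weights costs $O(p^{-1})$. Omitting the multiples of $p$ costs $O(p^{-1/2+2\eta})$. Hence $|t_f-L(f,1)|\le p^{-1/3}$. By Kato \cite[Corollary 14.3]{Kato}, if $L(f,1)\ne0$ then the factor of $J$ attached to $f$ has finitely many rational points. So only forms with $L(f,1)=0$ occur in $J(\Q)\otimes\C$.
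\end{proof}

We also need some traces on $H^1(X(\C),\Q)$. Write $\sigma(m)$ for the sum of the divisors of $m$, and let $w$ be any of the Atkin--Lehner involutions $w_\zeta$.

\begin{lemma}\label{lem:trace}
Let $m\le p^4$ and $a$ be prime to $p$. Then
\[
\Tr(t)\ge\tfrac{3}{20}V,\qquad
\Tr(tT_m\langle a\rangle)\ge-p^{1+5\eta}m,\qquad
|\Tr(tT_mwU_p\langle a\rangle)|\ll p^{2+\eta}\sigma(m).
\]
\end{lemma}

\begin{proof}
We sum the Eichler--Selberg formula \cite[Theorem 2.2]{SV} over the even characters modulo $p$. For $r\le p^6$ prime to $p$, it expresses $\Tr(T_r\langle a\rangle)$ as a sum of four terms. Two of them are non-negative, and one of these equals $V/6$ when $r=a=1$. Put $b=a^{-1}$ in $\F_p$. The elliptic and hyperbolic terms are respectively
\[
\ll p^{1+\eta}r^{1/2}\,\#\{s : s^2<4r,\ s\equiv\pm(b+ar)\}
\qquad\text{and}\qquad
\ll p\sum_{e\mid r,\ e\equiv\pm b}e .
\]
The congruences are modulo $p$, and we have used the trivial bound for class numbers.

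Put $r=nm$, and sum over $n\le p^{1+2\eta}$ with weight $1/n$. In a dyadic range $n\asymp N$ there are $\ll\sqrt{Nm}$ values of $s$, and each allows $\ll p^{2\eta}$ values of $n$. So the elliptic terms contribute $\ll p^{1+3\eta}m\log p$. In the hyperbolic terms write $e=n_1m_1$ with $m_1\mid m$ and $n=n_1n_2$. Each $m_1$ allows $\ll p^{2\eta}$ values of $n_1$, and $e/n=m_1/n_2$. So these contribute $\ll p^{1+2\eta}\sigma(m)\log p$. The first two inequalities now follow from the identity $T_nT_m=\sum_{e\mid(n,m)}e\langle e\rangle T_{nm/e^2}$.

The operator $tT_mwU_p\langle a\rangle$ exchanges the $\chi$- and $\bar\chi$-eigenspaces of the diamond operators. Only the eigenspaces with $\chi^2=1$ contribute to its trace, and they have dimension $O(p)$. As $U_p$ has norm at most $\sqrt p$, the last inequality follows from Lemma~\ref{lem:kato}.
\end{proof}

\section{Curves of Small Degree on $X\times X$}

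We play Hecke operators off against gonality, as Kenku and Momose \cite{KM} do for automorphisms. The last step of the proof follows Edixhoven \cite{Edixhoven}.

\begin{prop}\label{prop:hecke}
Let $Z\subset X\times X$ be an irreducible curve over $\Qbar$ whose two projections are non-constant and of degree at most $V/2000$. If $(y,z)\in Z$ with $y$ and $z$ non-cuspidal, then the corresponding elliptic curves are linked by a cyclic isogeny of degree at most $p^4$.
\end{prop}

\begin{proof}
Let $S=\langle2\rangle^{-1}T_2^2-3$. This is the symmetric correspondence of degree $6$ that sends $(E,R)$ to the sum of the $(E/C,2^{-1}R)$, with $C$ cyclic of order $4$.

We claim that $S$ commutes with every endomorphism of $J_{\Qbar}$. A newform of weight $2$ and prime level has no complex multiplication, since a Hecke character of type $(1,0)$ cannot have trivial conductor. So its Galois representation is irreducible on every open subgroup \cite{Ribet}. An endomorphism can therefore link the representations of two newforms only if they are twists of each other. The eigenvalue $a_2^2/\chi(2)-3$ of $S$ is invariant under twisting, and the claim follows.

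Consequently, for all points $x$ and $x'$, the effective divisors
\[
ZS(x)+SZ(x')\qquad\text{and}\qquad SZ(x)+ZS(x')
\]
are linearly equivalent. Their degree is less than $7V/800$, which is a lower bound for the gonality of $X$ \cite{Abramovich}. So they are equal. Taking $x'$ general, we find that $ZS=SZ$ as correspondences.

Let $\Gamma$ be the image of $\Gamma_1(p)$ in $\PSL_2(\R)$. Let $\Gamma'$ be the group generated by the double coset that defines $S$; it contains $\Gamma$ with infinite index. Let $\tilde Z$ be an irreducible component of the inverse image of $Z$ in $\HH\times\HH$, and let $G\subset\PSL_2(\R)^2$ be its stabilizer. The curve $Z$ commutes with all powers of $S$. So for each $\beta\in\Gamma'$ there are $\gamma\in\Gamma$ and $\delta\in\Gamma'$ with $(\beta,1)\tilde Z=(\gamma,\delta)\tilde Z$. It follows that $G\cap\Gamma^2$ has infinite index in $G$.

Lift $G$ to the universal cover $\mathbb D$ of the normalization of $\tilde Z$. The quotient of that normalization by $G\cap\Gamma^2$ is an algebraic curve. So the lifted group contains a lattice with infinite index, and is therefore dense in $\operatorname{Aut}(\mathbb D)$. Each of the two maps $\mathbb D\to\HH$ then pulls the hyperbolic metric back to an invariant metric, and so is an isometry. Hence $\tilde Z$ is the graph of a M\"obius transformation. This commensurates $\Gamma$, and so is given by a primitive integer matrix, of determinant $m$ say. The image of $Z$ in $X(1)\times X(1)$ is the modular curve of level $m$, and comparing degrees gives $m\le V^2\le p^4$.
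\end{proof}

\section{An Auxiliary Modular Form}

\begin{prop}\label{prop:pairs}
There is a Galois-stable negligible set with the following property. Let $y$, $z$ be non-cuspidal points of $X$ whose $j$-invariants lie outside it, and whose elliptic curves are not linked by a cyclic isogeny of degree at most $p^4$. Then
\[
\langle y,tz\rangle\ge-O\bigl(p^{-1+3\eta}(|y|^2+h(z))+p^{3\eta}\bigr).
\]
\end{prop}

\subsection{Construction}
Write a curve with invariant differential as $\mathsf y^2=\mathsf x^3-27c_4\mathsf x-54c_6$, and let $\wp=\mathsf x(R)$. This is a modular form of weight $2$ on $\Gamma_1(p)$. Its minimal polynomial over $\C(c_4,c_6)$ is the $p$-division polynomial, which has degree $V$, coefficients in $\Z[c_4,c_6]$, and leading coefficient $p$. So the monomials $c_4^\alpha c_6^\beta\wp^\gamma$ of weight $12V$ with $\gamma<V$ are linearly independent, and there are at least $V^2/2$ of them. On the Tate curve $(\G_m/u^{p\Z},u^e)$ with $0<e<p$, each is a power series in $u$ with integer coefficients. Its coefficients up to $u^{p^8}$ are at most $p^{O(V)}$.

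We look for a non-zero integer combination $F$ of products of two such monomials, one in each variable, whose divisor on $X\times X$ contains $\sum k_nT_n$. There are $\gg p^8$ unknowns.

The components of $T_n$ are the curves
\[
C_{e,m}=\{((E/C,eR),(E,R)) : C\text{ cyclic of order }m\},\qquad e^2m=n .
\]
These are distinct for distinct $(e,m)$, because $e<p/2$. Let $\psi(m)$ be the degree of $C_{e,m}$ over $X$, so that $\sum_{e^2m=n}\psi(m)=\sigma(n)$. Expand $F$ on the pair of Tate curves $(\G_m/u_1^{p\Z},u_1^e)$ and $(\G_m/u_2^{p\Z},u_2)$. Then $C_{e,m}$ has the branch $u_1=u_2^m$.

Suppose $F$ vanishes to order $\nu$ along $C_{e,m}$. Then $((u_1\partial/\partial u_1)^\nu F)(u^m,u)$ is the expansion of a modular form of weight $24V+2\nu$ on a group of index $V\psi(m)$. So $F$ vanishes to order $\nu+1$ as soon as the first $(24V+2\nu)V\psi(m)/12+1$ coefficients of this series vanish. In all, we must solve
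\[
\ll V^2\sum k_n\sigma(n)+V\sum k_n^2\sigma(n)\ll V^2kB+Vk^2\log p\ll p^{8-\eta}
\]
linear equations, with integer coefficients of size $p^{O(k)}$. By Siegel's lemma there is a solution $F\ne0$ whose coefficients have size $p^{O(k)}$.

The divisor of $F$ has bidegree $(V^2,V^2)$. Put $f(y,z)=F(y,z)/(\Delta(y)\Delta(z))^V$, a rational function on $X\times X$. We have $|\wp|_v\le C_v\max(|c_4|_v^{1/2},|c_6|_v^{1/3})$, where $C_v=|p|_v^{-1}$ at the finite places and $C_v=O(p^2)$ at the infinite ones. Hence
\begin{equation}\label{eqn:fbound}
\log|f(y,z)|_v\le b_v+V\log^+|j(y)|_v+V\log^+|j(z)|_v,\qquad\sum_vb_v\ll k\log p .
\end{equation}

\subsection{Proof of Proposition~\ref{prop:pairs}}
The norm of $f$ down to $\Q(j_1,j_2)$ is a polynomial $\Phi(j_1,j_2)$. By \eqref{eqn:fbound}, its degree and logarithmic height are $p^{O(1)}$. Let $\Phi_0$ be the product of its distinct irreducible factors that involve both variables. Our negligible set consists of $0$ and $1728$, the roots of the factors of $\Phi$ in one variable, and the roots of the resultant of $\Phi_0$ and $\partial\Phi_0/\partial j_1$ with respect to $j_1$.

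Let $y$ and $z$ be as in the proposition, and let $i$ be the order of vanishing of $F(\cdot,z)$ at $y$. The $j$-map is \'etale at $y$ and $z$. So at most one branch of $\divv F$ passes through $(y,z)$, and it is smooth and transverse to $X\times\{z\}$. If $i>0$, then $i$ is the multiplicity in $\divv F$ of a component that is not a fibre. The projections of that component have degree at most $V^2/i$. By Proposition~\ref{prop:hecke} and our hypothesis, $V^2/i>V/2000$. So in all cases
\begin{equation}\label{eqn:index}
i\ll V .
\end{equation}

Let $D$ be the divisor of $F(\cdot,z)$, which has degree $V^2$. It is linearly equivalent to a cuspidal divisor, so the vectors of its points add up to zero. We intersect $\xi$ with the principal divisor of $f(\cdot,z)$. By \eqref{eqn:fbound}, \eqref{eqn:logj} and Lemma~\ref{lem:xi},
\begin{equation}\label{eqn:zeros}
\sum_{x\in D}h_\xi(x)=\frac{V^2\xi^2}{2g}+\sum_v\int\log|f(\cdot,z)|_v\,d\mu_v\ll k\log p+Vh(z).
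\end{equation}
By hypothesis, $y$ does not lie in any $T_n(z)$ occurring in $t$. So
\[
D=\sum k_nT_n(z)+iy+D',
\]
where $D'$ is effective and does not contain $y$. Pair this with $y$, and apply \eqref{eqn:mumford} to each point of $D'$. As $h_\xi\ge0$, we get
\[
-k\langle y,tz\rangle=i|y|^2+\sum_{x\in D'}\langle y,x\rangle
\le i|y|^2+V^2(h_\xi(y)+\kappa)+\sum_{x\in D}h_\xi(x).
\]
We now insert \eqref{eqn:index} and \eqref{eqn:zeros} and divide by $k$. Since $V/k\asymp p^{-1+2\eta}$ and $h_\xi(y)\ll(|y|^2+1)/V$, the proposition follows. \qed

\section{Isogenous Conjugates}

Proposition~\ref{prop:pairs} says nothing about conjugates of $P$ that are linked to $P$ by an isogeny of small degree. These may be all of the conjugates. We first move $P$ within its isogeny class, so that they come from few $j$-invariants.

\subsection{Moving to the centre}
Let $P=(E,\pm R)$ be non-cuspidal of degree at most $p^{1-\eps}$, and put $K=\Q(P)$. We call $P$ \emph{central} if every conjugate of $E$ that is isogenous to $E$ is linked to it by a cyclic isogeny of squarefree degree prime to $p$.

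\begin{lemma}\label{lem:centre}
There is a $K$-rational isogeny $\phi:E\to E_0$ such that $\phi(R)\ne0$ and $(E_0,\pm\phi(R))$ is central.

If $P$ is central, then at most $p^{\eta}$ conjugates of $j(E)$ are linked to it by cyclic isogenies of degree at most $p^4$. Each of them generates the field $\Q(j(E))$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:large}, $E$ does not have complex multiplication. We use the description of Elkies \cite{Elkies}. The curves isogenous to $E$ over $\Qbar$ are the vertices of a restricted product of trees, one for each prime. The group $\mathcal G$ of those $\sigma\in\Gal(\Qbar/\Q)$ with $E^\sigma$ isogenous to $E$ acts on each tree. In each tree the orbit of $E$ is finite, so it has a centre, which is a vertex or the midpoint of an edge. Let $E_0$ have as its components the central vertices nearest to those of $E$. Then the cyclic isogeny $\phi:E\to E_0$ has $K$-rational kernel, and the isogenies from $E_0$ to its conjugates have squarefree degree.

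It remains to examine the tree at $p$. Fix a place above $p$. The curve $E$ becomes semistable over an extension with ramification index at most $6p^{1-\eps}<p-1$. So $R$ is not in the formal group, which therefore has height $1$. Galois acts on any other $K$-rational subgroup of order $p$ by the cyclotomic character. This character is ramified over that extension, so such a subgroup lies in the formal group. The same holds for every conjugate of $(E,R)$.

Suppose that the orbit of $E$ in the tree at $p$ is not a single vertex. Let $C\subset E[p]$ be the first step from $E$ towards the centre; it is $K$-rational. For some $\sigma\in\mathcal G$, the path from $E$ to $E^\sigma$ passes through the centre. The cyclic isogeny $\theta:E\to E^\sigma$ then kills $C$, and its dual kills $C^\sigma$. At least one of $\theta$, $\hat\theta$ has a kernel on the formal group. Hence $C\ne\langle R\rangle$, and so $\phi(R)\ne0$.

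Now apply the same reasoning to $(E_0,\phi(R))$. If its orbit at $p$ were not a single vertex, then $p$ would divide $\deg\theta$ exactly once, and both $\theta$ and $\hat\theta$ would have a kernel on the formal group. This is impossible in height $1$. So $(E_0,\pm\phi(R))$ is central.

Now let $P$ be central. Each tree is bipartite, so sending $\sigma$ to the degree of the cyclic isogeny $E\to E^\sigma$ is a homomorphism $\mathcal G\to\Q^\times/\Q^{\times2}$. Its kernel is the stabilizer of $j(E)$, and this gives the last assertion. Its image is a group of order $2^r\le p$. We can choose $r$ primes such that an element of the image is determined by which of them divide it. An integer up to $p^4$ has $O(\log p/\log\log p)$ prime factors, and $r\ll\log p$. So at most $p^{o(1)}$ elements of the image are $\le p^4$.
\end{proof}

\subsection{Packets}
Let $P$ be central, and put $b=[\Q(P):\Q(j(E))]$. By a \emph{packet} we mean the sum of the $b$ conjugates of $P$ that have a given $j$-invariant. Let $\bQ$ be the packet containing $P$.

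\begin{prop}\label{prop:packets}
Let $P$ be central of degree at most $p^{1-\eps}$, with $j(P)$ outside a negligible set, and put $h=h(P)$. Then $\langle\bQ,t\bQ\rangle\ge bh/7$. If $\bQ'$ is a packet whose elliptic curve is linked to $E$ by a cyclic isogeny of degree $m\le p^4$, then
\[
\langle\bQ,t\bQ'\rangle\ge-p^{-\eps/3}bh .
\]
\end{prop}

\begin{proof}
We allow $m=1$ and $\bQ'=\bQ$. A point of $Y=Y_m$ is an elliptic curve with a symplectic basis of its $p$-torsion and a cyclic isogeny $\phi$ of degree $m$. Each $u\in(\F_p^2\setminus0)/\pm1$ determines a $p$-torsion point up to sign. It thus gives two maps $\pi_u,\pi'_u:Y\to X$, which record that point and its image under $\phi$. Both have degree $p\sigma(m)=V_Y/V$.

Choose a model of $E$ over $\Q(j(E))$, and a point $y\in Y$ that represents $E$ together with the given isogeny. By Lemma~\ref{lem:centre},
\[
\bQ=\sum_{u\in\mathcal O}\pi_u(y),\qquad \bQ'=\sum_{u\in\mathcal O'}\pi'_u(y),
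\]
where $\mathcal O$ and $\mathcal O'$ are orbits, of size $b$, of the mod $p$ Galois image. By Dickson's classification, every subgroup of $\GL_2(\F_p)$ is generated by three elements. So there are only $p^{O(1)}$ triples $(m,\mathcal O,\mathcal O')$, and we may fix one. The two sums above then define maps $\alpha$ and $\alpha'$ from $Y$ to $J$. Let $M$ and $N$ be the bundles on $Y$ with heights
\[
h_M=\langle\alpha,t\alpha'\rangle,\qquad
h_N=\tfrac12p^{1/2+\eta}\bigl(|\alpha|^2+|\alpha'|^2\bigr).
\]
By Lemma~\ref{lem:kato}, $N$ dominates $M$.

We first estimate $N$. Let $\pi$ be one of the $\pi_u$ or $\pi'_u$. Let $\xi'$ and $\lambda'$ be the pull-backs under $\pi$ of the bundles $\xi$ and $\lambda$ of $X$, divided by $\deg\pi$. By Lemma~\ref{lem:xi}, both $\xi'^2$ and $\|\xi'-\lambda'\|^2$ are $\ll(\log p)/V_Y$. A curve that is $m$-isogenous to a curve of height $0$ has height $\ll\log2m$. So \eqref{eqn:equi} gives $\|\lambda'-\lambda\|^2=2\lambda'\cdot\lambda\ll(\log p)/V_Y$. Therefore
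\[
2\,\xi'\cdot\lambda=\xi'^2+\|\xi'-\lambda\|^2\ll(\log p)/V_Y,
\]
that is, $\pi^*\xi\cdot\lambda\ll(\log p)/V$. Inequality \eqref{eqn:sum} applies to $\alpha$ and $\alpha'$ at all but finitely many points of $Y$. Comparing degrees, and using \eqref{eqn:equi} again, we find that
\[
\deg N\ll p^{1/2+\eta}bV_Y,\qquad N\cdot\lambda\ll p^{1/2+\eta}b\log p .
\]
We may thus apply Lemma~\ref{lem:most} with $A\ll p^{1/2+\eta}b$. By Proposition~\ref{prop:large} and \eqref{eqn:compare}, we may assume that $h\gg p^{1+\eps}$. So outside a negligible set,
\begin{equation}\label{eqn:packet}
\Bigl|\langle\bQ,t\bQ'\rangle-\frac{\deg M}{V_Y}h\Bigr|\le\tfrac12p^{-\eps/3}bh .
\end{equation}

Next we compute $\deg M$. It is the sum of $\Tr(t\,\pi'_{u'*}\pi_u^*)$ over the $b^2$ pairs $(u,u')\in\mathcal O\times\mathcal O'$. If $u'=au$, then $\pi'_{u'*}\pi_u^*=pT_m\langle a\rangle$. If $u$ and $u'$ are independent, it is $T_m$ composed with the correspondence sending $(E,R)$ to the sum of the $(E,R')$ for which $R$ and $R'$ have a given non-trivial Weil pairing. That correspondence has the form $wU_p\langle a\rangle$. By Lemma~\ref{lem:trace}, every pair contributes at least $-p^{1+5\eta}/V$ to $\deg M/V_Y$. When $\bQ'=\bQ$, each of the $b$ pairs with $u=u'$ contributes at least $3/20$. Since $b\le p^{1-\eps}$, the proposition follows from \eqref{eqn:packet}.
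\end{proof}

\section{Proof of Main Theorem}

We first show that the $j$-invariants of the central points of degree at most $p^{1-\eps}$ form a negligible set. Let $P$ be such a point, of degree $d$. Suppose that $j(P)$ lies outside the negligible sets of \eqref{eqn:compare} and of Propositions~\ref{prop:pairs} and~\ref{prop:packets}. Put $h=h(P)$. By Proposition~\ref{prop:large},
\[
h\asymp|P|^2\gg p^{1+\eps},
\]
and all the conjugates of $P$ have the same heights as $P$.

Let $\bP$ be the sum of these conjugates; its vector lies in $J(\Q)\otimes\R$. By \eqref{eqn:sum} we have $|\bP|^2\ll dh$. The $d/b$ packets are conjugate to each other, and $t\bP$ is rational. So Lemma~\ref{lem:kato} gives
\begin{equation}\label{eqn:upper}
\langle\bQ,t\bP\rangle=\frac bd\,\langle\bP,t\bP\rangle\ll p^{-1/3}bh .
\end{equation}

We now write $\bP$ as a sum of packets. The packet $\bQ$ contributes at least $bh/7$, by Proposition~\ref{prop:packets}. By Lemma~\ref{lem:centre}, at most $p^\eta$ other packets are linked to it by cyclic isogenies of degree at most $p^4$, and each contributes at least $-p^{-\eps/3}bh$. The remaining packets give at most $bd$ pairs of points. By Proposition~\ref{prop:pairs}, each such pair contributes at least $-O(p^{-1+3\eta}h)$. Altogether
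\[
\langle\bQ,t\bP\rangle\ge bh\Bigl(\frac17-p^{\eta-\eps/3}-O(p^{3\eta-\eps})\Bigr).
\]
For large $p$ this contradicts \eqref{eqn:upper}.

Now let $(E,\pm R)$ be any non-cuspidal point of degree $d\le p^{1-\eps}$. By Lemma~\ref{lem:centre}, $E$ is isogenous, over a field of degree $d$, to a curve $E_0$ whose $j$-invariant lies in the negligible set just found. We apply the isogeny theorem of Masser and W\"ustholz, in the form \cite[Th\'eor\`eme 1.4]{GR}. It gives an isogeny $E_0\to E$ of degree
\[
\ll d^2\bigl(h(j(E_0))+\log2d\bigr)^2\le p^{O(1)} .
\]
So $j(E)$ also lies in a negligible set. At most $V$ points of $X$ lie above each $j$-invariant, and there are $p-1$ cusps. This completes the proof. \qed

\bigskip

\noindent\textbf{Remark.}
Exceptions enter the argument at two places: in Lemma~\ref{lem:most}, and at the points where the support of $\divv F$ is singular or tangent to a fibre. Showing that no point of low degree is exceptional in either sense would give the bound $p\ll_\eps d^{1+\eps}$ for torsion primes in degree $d$. We have not been able to do this.

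\end{document}
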